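\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\title{The Dimension of Limit Curves in the Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Barbot showed that a hyperbolic action of a surface group on the projective plane is topologically linearisable, and that its invariant Jordan curve is Lipschitz only when it is a line. We compute the Hausdorff dimension of this curve for every hyperbolic action. Unless the curve is a line, the dimension is $\frac12$ plus a pressure, and it equals $\frac32$ exactly when the linear part is unimodular. The result is obtained through the study of Gibbs measures: for every Anosov representation into $SL(3,\R)$ whose limit set is not contained in a line, their dimension is the Lyapunov dimension. As a corollary, the limit set carries a Patterson--Sullivan measure of full dimension. The critical Hausdorff measure is always finite, and we show that it can vanish.
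\end{abstract}

\section{Introduction}

A closed oriented surface group $\Gamma$ has three familiar families of actions preserving a Jordan curve. In each of them, one would like to measure how irregular the curve is.

\begin{enumerate}
\item \emph{Quasi-fuchsian actions on the Riemann sphere.} The curve is a circle, or else its Hausdorff dimension is greater than $1$ \cite{Bow79}.
\item \emph{Convex projective actions on $\R P^2$.} The curve is of class $C^1$, so its dimension is always $1$.
\item \emph{Hyperbolic actions on $\R P^2$.} They were introduced by Barbot \cite{Bar01}, and they are our main concern.
\end{enumerate}

A \emph{hyperbolic action} is given by a morphism of the form
\[
\rho(\gamma)=\begin{pmatrix}\rho_1(\gamma)&0\\ c(\gamma)&1\end{pmatrix},
\qquad \rho_1(\gamma)=e^{u(\gamma)}\rho_0(\gamma).
\]
Here $\rho_0\colon\Gamma\to SL(2,\R)$ lifts a cocompact fuchsian representation, and $u\colon\Gamma\to\R$ is a morphism of stable norm $\|u\|<\frac12$, as in \cite[Remark 2.2]{Bar01}. The stable norm is the supremum of the ratios between $|u(\gamma)|$ and the translation length of $\rho_0(\gamma)$. (The lattices with torsion allowed in \cite{Bar01} reduce to this case by passing to a subgroup of finite index.)

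The main theorem of \cite{Bar01} provides a homeomorphism $f$ of $\R P^2$ conjugating the linear action $\rho_1$ to $\rho$, and asserts that $f$ is Lipschitz only if it is projective. The image by $f$ of the line at infinity $d_\infty$ is an invariant Jordan curve $\Lambda(\rho)$, which is a line exactly when $f$ is projective. Question 6 of \cite{Bar01} asks for the regularity of this curve.

Fix a point $o$ of the hyperbolic plane, and let $\ell(\gamma)$ be the distance from $o$ to $\rho_0(\gamma)o$. Let $P(u)$ be the critical exponent of the series $\sum_{\gamma}e^{-u(\gamma)-t\ell(\gamma)}$.

\begin{thmA}
Let $\rho$ be a hyperbolic action whose linearisation $f$ is not projective. Then every arc of $\Lambda(\rho)$ has Hausdorff and box dimension
\[ s=\tfrac12+P(u)\in[\tfrac32,2), \]
and $\cH^s(\Lambda(\rho))$ is finite. We have $s=\frac32$ if and only if $u=0$. In that case, $f$ maps every Borel subset of $d_\infty$ of positive length onto a set of Hausdorff dimension $\frac32$.
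\end{thmA}

Thus the dimension does not depend on the translation part $c$, as long as $c$ is not a coboundary. The theorem cannot be strengthened by asserting that the measure is positive: there are such actions with $u=0$ and $\cH^{3/2}(\Lambda(\rho))=0$ (Proposition \ref{vanish}).

Theorem A is a special case of a statement on Anosov representations. Let $\sigma_1\ge\sigma_2\ge\sigma_3$ denote singular values. A representation $\rho$ of a word hyperbolic group $\Gamma$ into $SL(3,\R)$ is \emph{Anosov} if $(\sigma_1/\sigma_2)(\rho(\gamma))$ is bounded below by a growing exponential function of the word length of $\gamma$. Its \emph{limit set} $\Lambda\subset\R P^2$ is the closure of the set of attracting fixed points. Put
\[
\varphi^s=\Big(\frac{\sigma_2}{\sigma_1}\Big)^{s}\quad(0\le s\le1),
\qquad
\varphi^s=\frac{\sigma_2}{\sigma_1}\Big(\frac{\sigma_3}{\sigma_1}\Big)^{s-1}\quad(s\ge1).
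\]
The \emph{affinity exponent} $s(\rho)$ is the critical exponent of $\sum_\gamma\varphi^s(\rho(\gamma))$.

\begin{thmB}
Let $\rho$ be an Anosov representation of a non-elementary hyperbolic group into $SL(3,\R)$. Assume that $\Lambda$ is not contained in a line, and let $s=s(\rho)$. Then every non-empty open subset of $\Lambda$ has Hausdorff and box dimension $s$, and $\cH^s(\Lambda)$ is finite. The Patterson--Sullivan measure associated to $\varphi^s$ is exact dimensional of dimension $s$.
\end{thmB}

The hypothesis cannot be dropped, as the linear actions show. When $\Lambda$ lies in a line, it is the limit set of a convex cocompact fuchsian group acting on this line, and its dimension is classical. The main step in the proof of Theorem B is the following result, whose terms are defined in section \ref{prelim}.

\begin{thmC}
Under the hypotheses of Theorem B, let $m$ be a Gibbs measure with entropy $h$ and contraction exponents $\chi_1<\chi_2$. Then its image on $\Lambda$ is exact dimensional, of dimension
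\[ \min\Big\{\frac h{\chi_1},\ 1+\frac{h-\chi_1}{\chi_2}\Big\}. \]
\end{thmC}

Let us compare these statements with earlier work. Barbot proved in \cite{Bar10} that hyperbolic actions are Anosov and that their curves are H\"older. The inequality $\dim_H\Lambda\le s(\rho)$ is due to Pozzetti, Sambarino and Wienhard \cite{PSW}. The closest result is that of Li, Pan and Xu \cite{LPX}, completed with Jiao in \cite{JLPX}: they prove $\dim_H\Lambda=s(\rho)$ for \emph{irreducible} representations, using stationary measures of Zariski dense random walks. This part of Theorem B is therefore theirs. Yao \cite{Yao} showed that this dimension exceeds $1$ for irreducible surface group representations outside the Hitchin component.

Hyperbolic actions fix a point, so they are not covered by these results. Section 1.3 of \cite{LPX} asks whether the dimension is close to $\frac32$ for the small deformations of a unimodular linear action which fix a point but no line. It also asks whether some Patterson--Sullivan measure has the dimension of the limit set. Theorem A answers the first question, with an exact formula valid in the whole range $\|u\|<\frac12$. Theorem B answers the second one, also in the irreducible case.

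Our curves resemble graphs of Weierstrass-type functions, for which a similar dichotomy was found by Ren and Shen \cite{RS}; see also \cite{Liu}. Self-affine measures in all dimensions are treated in \cite{LPZ}. Li, Pan, Tong and Xu have studied non-linear planar iterated function systems. We know their work only through the accounts in \cite{LPZ,Liu}, and it may offer another route to the dimension of the set $\Lambda$.

The plan of the proof is the one of B\'ar\'any, Hochman and Rapaport \cite{BHR}, also followed in \cite{LPX}. A Ledrappier--Young formula reduces the problem to the projections of the measure from points of $\Lambda$ (section \ref{LY}), and these are studied through the growth of entropy under convolution, as initiated by Hochman \cite{Hoc}. We replace the inverse theorem of \cite{Hoc} by a direct argument (section \ref{proj}). If the projections were too small, many pairs of words would give nearly translated copies of one measure, at a positive proportion of scales. Each such scale would reveal a definite amount of information on the word, whereas the chain rule shows that almost none is left to reveal. The decomposition into pairs is inspired by Varj\'u \cite{Var}, and the summation of small gains over scales is close in spirit to Kittle and Kogler \cite{KK}. The argument needs neither Zariski density nor independence of the letters.

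\section{Preliminaries}\label{prelim}

\subsection{Notation}

Let $\rho$ be as in Theorem B. The letters $C$, $c>0$ and $\theta\in(0,1)$ denote constants which may change from line to line, and $x\asymp y$ means $C^{-1}y\le x\le Cy$. The plane $\R P^2$ carries the angle metric $d$. A measure $\mu$ is \emph{exact dimensional of dimension $s$} if $\log\mu(B(x,r))/\log r\to s$ as $r\to0$, for $\mu$-almost every $x$. Every set of positive measure then has Hausdorff dimension at least $s$.

The kernel of $\rho$ is finite, and $\rho(\Gamma)$ is virtually torsion-free by Selberg's lemma. A torsion-free Anosov subgroup of $SL(3,\R)$ is free or a closed surface group \cite{CT}. Passing to a subgroup of finite index changes neither $\Lambda$ nor $s(\rho)$. We therefore assume that $\Gamma$ is a free group or a closed oriented surface group.

There are a finite alphabet $\cA$, an irreducible transition relation $a\to b$, elements $\gamma_a\in\Gamma$ and non-empty compact sets $K_a\subset\partial\Gamma$ with the following properties.
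\begin{itemize}
\item[(C1)] The $K_a$ cover $\partial\Gamma$. They are the closures of their interiors, these interiors are disjoint, and their boundaries are finite. Moreover $K_a=\gamma_aK'_a$, where $K'_a=\bigcup_{a\to b}K_b$.
\item[(C2)] For an admissible word $w=w_0\cdots w_{n-1}$, put $\gamma_w=\gamma_{w_0}\cdots\gamma_{w_{n-1}}$ and $K_w=\gamma_wK'_{w_{n-1}}$. When $w$ runs through the prefixes of an infinite admissible sequence, the $\gamma_w$ form a quasi-geodesic with uniform constants, converging to the only point of $\bigcap K_w$.
\end{itemize}
For free groups, take reduced words. For surface groups, this is the Bowen--Series coding \cite{BS,Ser}. All words are admissible from now on. If $w\ne w'$ have the same length, then $K_{w'}$ misses the interior of $K_w$. In particular $\gamma_w\ne\gamma_{w'}$ if they also have the same last letter.

Let $\Sigma$ be the space of two-sided admissible sequences, with shift $T$. For $\omega\in\Sigma$, we denote by $\alpha=(\omega_i)_{i<0}$ its \emph{past} and by $(\omega_i)_{i\geq0}$ its \emph{future}. We write $\alpha w$ for the past $\alpha$ followed by the word $w$. Put
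\[ W_n=\omega_0\cdots\omega_{n-1},\qquad \alpha_n=\alpha W_n,\qquad g_n=\rho(\gamma_{W_n}). \]
The sequence $\omega$ defines a quasi-geodesic through the identity. Its forward endpoint $x$ depends only on the future, and its backward endpoint $y$ only on the past. The pairs $(x,y)$ form a compact set of pairs of distinct points.

\subsection{The splitting and the projections}

We recall the standard properties of Anosov representations (see \cite{BPS}). There are equivariant H\"older maps $\xi$ and $\xi^*$ from $\partial\Gamma$ to points and to lines of $\R P^2$. The point $\xi(x)$ lies on $\xi^*(y)$ if and only if $x=y$, and $\xi(\partial\Gamma)=\Lambda$. Put
\[ X(\omega)=\xi(x),\qquad V(\alpha)=\xi(y),\qquad V^*(\alpha)=\xi^*(y). \]
Then $E_1=X$, $E_2=\xi^*(x)\cap\xi^*(y)$ and $E_3=V$ form a H\"older splitting of $\R^3$ over $\Sigma$, with angles bounded below. The matrix $g_n$ maps $E_i(T^n\omega)$ onto $E_i(\omega)$, multiplying lengths by a factor $\asymp\sigma_i(g_n)$. Finally, for $\gamma\neq1$, the eigenvalues of $\rho(\gamma)$ are real, and the ratios of their consecutive moduli are at least $e^c$.

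Choose, measurably in $\alpha$, orthonormal linear forms $A_\alpha,B_\alpha$ vanishing on $V(\alpha)$, with $\ker B_\alpha=V^*(\alpha)$. The function $\pi_\alpha=A_\alpha/B_\alpha$ is the projection from the point $V(\alpha)$, in an affine coordinate on the pencil of lines through this point. Put
\[ Y(\omega)=\pi_\alpha(X(\omega)). \]
If $\alpha$ ends with the letter $a$, then $|B_\alpha|\ge c$ on the unit vectors representing $\xi(K'_a)$. Hence $\pi_\alpha$ is uniformly bounded and uniformly Lipschitz on this set.

Since $g_n$ maps the flag $(V,V^*)(\alpha_n)$ to the flag $(V,V^*)(\alpha)$, the projections transform affinely:
\begin{equation}\label{affine}
\pi_\alpha\circ g_n=\pm e^{-\tau_n}\pi_{\alpha_n}+\text{constant}.
\end{equation}
Here $e^{-\tau_n}$ is the factor of $g_n$ on $V^*/V$ divided by its factor on $\R^3/V^*$. It depends only on $\alpha$ and $W_n$, and $\tau_n$ is the Birkhoff sum of the H\"older function $\tau=\tau_1$. Similarly, let $e^{-\tau'_n}$ be the factor of $g_n$ on $E_3$ divided by its factor on $E_1$, and let $\tau'=\tau'_1$. We have
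\[ e^{-\tau_n}\asymp(\sigma_2/\sigma_1)(g_n),\qquad e^{-\tau'_n}\asymp(\sigma_3/\sigma_1)(g_n). \]
In particular $\tau_n$ and $\tau'_n-\tau_n$ are both at least $cn-C$.

\begin{lem}\label{shape}
If $\omega$ and $\bar\omega$ have the same past and the same word $W_n$, then
\[
|Y(\omega)-Y(\bar\omega)|\le Ce^{-\tau_n},\qquad
d(X(\omega),X(\bar\omega))\le C\big(|Y(\omega)-Y(\bar\omega)|+e^{-\tau'_n}\big).
\]
In particular, $\xi(K_w)$ has diameter at most $C\theta^{|w|}$.
\end{lem}

\begin{proof}
The first inequality follows from \eqref{affine}. Write $X(\bar\omega)=[e_1+s_2e_2+s_3e_3]$, where $e_i$ is a unit vector of $E_i(\omega)$. Then $Y(\bar\omega)-Y(\omega)=s_2A_\alpha(e_2)/B_\alpha(e_1)$, and this has modulus $\asymp|s_2|$. The corresponding coordinates of $X(T^n\bar\omega)$ in the splitting at $T^n\omega$ are bounded. Applying $g_n$, we get $|s_3|\le Ce^{-\tau'_n}$.
\end{proof}

A \emph{Gibbs measure} $m$ is the equilibrium state of a H\"older function on $\Sigma$ \cite{Bow75}. It is ergodic and has full support. The conditional laws $m_\alpha$ of the future given the past can be defined for every $\alpha$, with the following properties.
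\begin{itemize}
\item[(G1)] Conditioning $m_\alpha$ on a cylinder $[w]$ and shifting gives $m_{\alpha w}$.
\item[(G2)] If $w$ may follow $\alpha$, then $m_\alpha[w]\asymp m[w]$. Up to a bounded factor, this is the exponential of the Birkhoff sum of the potential minus $|w|$ times its pressure.
\item[(G3)] If $\alpha$ and $\alpha'$ have the same last $q\ge1$ letters, then $m_\alpha\le(1+C\theta^q)m_{\alpha'}$.
\end{itemize}
We regard functions on $\Sigma$ as random variables under $m$. Let $h$ be the entropy of $m$, and let $\chi_1=\E\,\tau$ and $\chi_2=\E\,\tau'$. We denote by $\mu$ the law of $X$; this is the measure of Theorem C. We denote by $\nu_\alpha$ the law of $Y$ given $\alpha$.

\subsection{Gaussian smoothing}

We write $H$ for entropy and $I$ for mutual information. Let $Y$ be any bounded real random variable, with law $\nu$. Let $Y_t$ be the sum of $Y$ and of an independent centred Gaussian variable of standard deviation $r=e^{-t}$, whose density we denote by $G_r$. For $t>t'$, we obtain $Y_{t'}$ by adding independent noise to $Y_t$. Put $e_\nu(t)=I(Y;Y_t)$. We use the following standard facts (see \cite{CoT}).
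\begin{itemize}
\item[(I1)] $e_\nu(t)=H(\lfloor e^tY\rfloor)+O(1)$, with a universal constant. Hence $e_\nu(t)/t\to p$ if $\nu$ is exact dimensional of dimension $p$ \cite{You}.
\item[(I2)] (De Bruijn's identity.) $e_\nu'(t)=1-r^2J(\nu*G_r)\in[0,1]$, where $J(F)=\int F'^2/F$.
\item[(I3)] Let $W$ be a variable such that $(W,Y)$ is independent of the noise. Then $I(W;Y_t)$ increases to $I(W;Y)$ as $t\to\infty$. For $t>t'$, we have $I(W;Y_t)-I(W;Y_{t'})=I(W;Y_t\mid Y_{t'})$. By the chain rule, this difference does not increase when we condition on a function of $W$.
\item[(I4)] If $W$ takes two values, each with probability at least $c$, and $F,\bar F$ are the two conditional densities of $Y_t$, then
$\frac c4\|F-\bar F\|_1^2\le I(W;Y_t)\le\|F-\bar F\|_1$.
\end{itemize}

The next lemma says that small translations of a measure are visible at any scale where its entropy does not grow at the maximal rate.

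\begin{lem}\label{detect}
Let $r=e^{-t}$ and $F=\nu*G_r$. Assume that $e'_\nu(t)\le1-\kappa$ with $\kappa>0$, and put $\kappa'=(\kappa^3/3)^{1/2}$. If $|D|\le\kappa'r$, then
\[ \|F(\cdot+D)-F\|_1\ge\frac{\kappa'|D|}{2r}. \]
\end{lem}

\begin{proof}
The variable $S=r(F'/F)(Y_t)$ is the conditional expectation of the standard Gaussian variable $(Y-Y_t)/r$ given $Y_t$. Hence $\E S^4\le3$. By (I2), $\E S^2\ge\kappa$. H\"older's inequality $\E S^2\le(\E|S|)^{2/3}(\E S^4)^{1/3}$ gives $r\|F'\|_1=\E|S|\ge\kappa'$. On the other hand, $\|F''\|_1\le\|G_r''\|_1\le r^{-2}$. By Taylor's formula, the left-hand side is at least $\kappa'|D|/r-D^2/(2r^2)$.
\end{proof}

\section{Reduction to the projections}\label{LY}

Put
\[ \eta=I(\omega_0;Y\mid\alpha)=h-H(\omega_0\mid Y,\alpha),\qquad p=\eta/\chi_1 . \]
The following proposition is a Ledrappier--Young formula \cite{LY}. We prove it by the method of Feng and Hu \cite{FH}.

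\begin{prop}\label{formula}
For almost every $\alpha$, the measure $\nu_\alpha$ is exact dimensional of dimension $p$. The measure $\mu$ is exact dimensional of dimension $p+(h-\eta)/\chi_2$. Moreover, $X$ almost surely determines the future.
\end{prop}

\begin{proof}
Fix $R>2\sup|Y|$. For $k\ge0$, let $S_k(\omega)$ be the set of futures following $\alpha$ whose value of $Y$ is within $Re^{-\tau_k}$ of $Y(\omega)$. Thus $S_0$ has full $m_\alpha$-measure. Put
\[
i(\omega)=-\log m_\alpha[\omega_0],\qquad
j_k(\omega)=-\log\frac{m_\alpha(S_k(\omega)\cap[\omega_0])}{m_\alpha(S_k(\omega))}.
\]
By \eqref{affine} and (G1), we have $m_\alpha(S_k(\omega)\cap[\omega_0])=m_\alpha[\omega_0]\,m_{\alpha_1}(S_{k-1}(T\omega))$. Iterating, we obtain for $0\le n\le k$
\[
-\log m_\alpha(S_k(\omega)\cap[W_n])=\sum_{0\le l<k}i(T^l\omega)-\sum_{n\le l<k}j_{k-l}(T^l\omega).
\]
By differentiation of measures on the line, $j_k$ converges almost surely to a function $j$ with $\E j=H(\omega_0\mid Y,\alpha)=h-\eta$. The Besicovitch covering lemma gives $m_\alpha\{\sup_kj_k>t\}\le Ce^{-t}$, so $\sup_kj_k$ is integrable. Maker's ergodic theorem \cite{Mak} then shows that $\sum_{l<k}|j_{k-l}-j|(T^l\omega)=o(k)$ almost surely. Together with Birkhoff's theorem, this gives almost surely, uniformly in $0\le n\le k$,
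\begin{equation}\label{mass}
-\log m_\alpha(S_k(\omega)\cap[W_n])=k\eta+n(h-\eta)+o(k).
\end{equation}
Since $\tau_k/k\to\chi_1$, the case $n=0$ proves the first assertion.

Let now $k=k(n)$ be the first integer with $\tau_k\ge\tau'_n-C_0$, where $C_0$ is a large constant. Then $k/n\to\chi_2/\chi_1>1$, and the right-hand side of \eqref{mass} is $n(p\chi_2+h-\eta)+o(n)$. By Lemma \ref{shape}, $X$ maps $S_k(\omega)\cap[W_n]$ into a ball of radius $Ce^{-\tau'_n}$ centred at $X(\omega)$. In view of (G2), this bounds the upper local dimension of $\mu$ by $p+(h-\eta)/\chi_2$.

For the other inequality, fix a word $v$ such that $K_v$ lies in the interior of $K_{v_0}$. Call $n$ \emph{good} if the future of $T^n\omega$ begins with $v$. Almost surely, there are infinitely many good times, and the ratios of consecutive ones tend to $1$. The projective map $g_n^{-1}$ is $(\sigma_1/\sigma_3)(g_n)$-Lipschitz. Hence, for good $n$ and a small constant $c$, the ball $B(X(\omega),ce^{-\tau'_n})$ meets $\Lambda$ only inside the image by $\xi$ of the interior of $K_{W_{n+1}}$. Every future mapped into this ball therefore begins with $W_{n+1}$, which proves the last assertion. Since $\pi_\alpha$ is Lipschitz, every such future also belongs to $S_k(\omega)$ if $C_0$ is large. By (G2), the ball has $\mu$-measure at most $Cm_\alpha(S_k(\omega)\cap[W_n])$, and \eqref{mass} concludes the proof.
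\end{proof}

\section{Study of the projections}\label{proj}

\begin{prop}\label{main}
Either $\eta=h$ or $p=1$.
\end{prop}

Theorem C follows at once. Indeed, $\eta\le h$ by definition, and $p\le1$ because $\nu_\alpha$ is a measure on the line. If $\eta=h$, then $h\le\chi_1$ and the dimension of $\mu$ is $h/\chi_1$. If $p=1$, then $h\ge\chi_1$ and the dimension is $1+(h-\chi_1)/\chi_2$.

We prove the proposition by contradiction. \emph{In the rest of this section, we assume that $\eta<h$ and $p<1$.} We put
\[ \delta=h-\eta,\qquad \eps=\delta/56,\qquad \kappa=(1-p)/2 . \]

\subsection{Two consequences of stationarity}

Define $\Phi_N(t)=I(W_N;Y_t\mid\alpha)$, which is a non-decreasing function of $t$.

\begin{lem}\label{little}
If $N=n+O(1)$ and $t\ge(\chi_1+2\eps)n-O(1)$, then $\Phi_N(\infty)-\Phi_N(t)=o(n)$.
\end{lem}

\begin{proof}
Let $\iota_\alpha(t)$ be the mutual information between $\omega_0$ and $Y_t$ under $m_\alpha$. It is at most $\log|\cA|$, and by (I3), $\E\,\iota_\alpha(t)$ increases to $\eta$. The chain rule, (G1) and \eqref{affine} give
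\[ \Phi_N(t)=\sum_{l<N}\E\,\iota_{\alpha_l}(t-\tau_l). \]
Each $\alpha_l$ has the law of $\alpha$, so $\Phi_N(\infty)\le N\eta$. With probability tending to $1$, we have $\max_{l\le N}\tau_l\le(\chi_1+\eps)n$. Therefore $\Phi_N(t)\ge N\,\E\,\iota_\alpha(\eps n/2)-o(n)=N\eta-o(n)$.
\end{proof}

Write $e_\alpha$ for $e_{\nu_\alpha}$. For $\lambda>0$, let $\mathcal S_\lambda(\alpha)$ be the set of $t\ge0$ such that $e'_\alpha>1-\kappa$ on the whole interval $[t,t+\lambda]$.

\begin{lem}\label{rough}
$\displaystyle\lim_{\lambda\to\infty}\ \limsup_{b\to\infty}\ \frac1b\,\E\,\mathrm{Leb}\big(\mathcal S_\lambda(\alpha)\cap[0,b]\big)=0$.
\end{lem}

\begin{proof}
By Proposition \ref{formula} and (I1), $e_\alpha(t)/t\to p$ almost surely and boundedly. Put $U(\alpha,t)=(e_\alpha(t+\lambda)-e_\alpha(t))/\lambda$. The mean of $\E\,U(\alpha,t)$ over $t\in[0,b]$ tends to $p$ as $b\to\infty$, and $U\ge p+\kappa$ on $\mathcal S_\lambda(\alpha)$. It is therefore enough to show that the mean of $\E(p-U)_+$ is small when $\lambda$ is large.

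For $t>0$, let $n(t)$ be the first $n$ with $\tau_n\ge t$. This is a stopping time, with $n(t)\le C(t+1)$ and $0\le\tau_{n(t)}-t\le C$. Apply (I3) to $W=(W_{n(t)},Y)$, and condition on $W_{n(t)}$. By \eqref{affine}, writing $n=n(t)$,
\[
\lambda U(\alpha,t)\ge\E\big[e_{\alpha_n}(t-\tau_n+\lambda)-e_{\alpha_n}(t-\tau_n)\,\big|\,\alpha\big]
\ge\E[e_{\alpha_n}(\lambda)\mid\alpha]-C .
\]
The second inequality holds because these functions are non-decreasing, $1$-Lipschitz, and uniformly bounded at $0$. Put $\psi(\alpha)=(p-e_\alpha(\lambda)/\lambda)_+$. We obtain $\E(p-U(\alpha,t))_+\le\E\,\psi(\alpha_{n(t)})+C/\lambda$. Along each sequence $\omega$, a given integer is equal to $n(t)$ for a set of $t$ of bounded length. Hence
\[
\int_0^b\E(p-U)_+\,dt\le C\sum_{n\le C(b+1)}\E\,\psi(\alpha_n)+\frac{Cb}\lambda\le C(b+1)\Big(\E\,\psi(\alpha)+\frac1\lambda\Big).
\]
Finally, $\E\,\psi(\alpha)\to0$ as $\lambda\to\infty$.
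\end{proof}

\subsection{Separation of words}

The hypothesis that $\Lambda$ is not contained in a line is used only in the next lemma. A \emph{conic} is the zero set of a non-zero quadratic form.

\begin{lem}\label{conic}
No non-empty open subset of $\Lambda$ is contained in a conic.
\end{lem}

\begin{proof}
Suppose that a non-zero form $Q$, linear or quadratic, vanishes on $\xi(O)$, where $O$ is open and non-empty. Choose $\gamma$ with repelling fixed point in $O$. Any point of $\partial\Gamma$ other than the attracting fixed point belongs to $\gamma^nO$ for large $n$. So any limit of the normalised forms $Q\circ\rho(\gamma)^{-n}$ vanishes on $\Lambda$.

By hypothesis, this is impossible for linear forms. A singular conic lies in the union of two lines, one of which would contain an open subset of $\Lambda$. Thus, if the lemma fails, $\Lambda$ lies in a smooth conic. Then $\pi_\alpha$ is injective on $\Lambda\setminus\{V(\alpha)\}$. Hence $(\alpha,Y)$ determines $X$, and almost surely $\omega_0$. This gives $\eta=h$, contrary to our assumption.
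\end{proof}

For each letter $a$, we can thus choose six points $X_{a,1},\dots,X_{a,6}$ of $\xi(K'_a)$ which do not lie on a conic. Fix a past $\alpha$. For a word $w$ following $\alpha$, with last letter $a$, put
\[ \pi_w=\pi_\alpha\circ\rho(\gamma_w),\qquad Z(w)=(\pi_w(X_{a,i}))_{1\le i\le6}\in\R^6 . \]
We use the supremum norm on $\R^6$.

\begin{lem}\label{sep}
Let $w\ne w'$ be words of length $n$ following $\alpha$, with the same last letter $a$. On $\xi(K'_a)$, the supremum norm and the Lipschitz constant of $\pi_w-\pi_{w'}$ are at most $C|Z(w)-Z(w')|$. Moreover, $|Z(w)-Z(w')|\ge e^{-C_1n}$ for some constant $C_1>\chi_1+2\eps$.
\end{lem}

\begin{proof}
By \eqref{affine}, $\pi_w-\pi_{w'}=Q/(B_{\alpha w}B_{\alpha w'})$ for some quadratic form $Q$. The denominator has modulus $\asymp1$ on unit vectors representing $\xi(K'_a)$. Evaluation at the six points is a norm on quadratic forms, so $\|Q\|\asymp|Z(w)-Z(w')|$. The first assertion follows.

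Let $g=\rho(\gamma_{w'}\gamma_w^{-1})$, which is not the identity, and write $A,B$ for $A_\alpha,B_\alpha$. Consider the quadratic form
\[ \bar Q(z)=A(z)B(gz)-A(gz)B(z). \]
Then $\bar Q\circ\rho(\gamma_w)$ is a multiple of $Q$, by a factor of modulus at most $e^{Cn}$. Hence $\|\bar Q\|\le e^{Cn}\|Q\|$. Let $z_1,z_2,z_3$ be unit eigenvectors of $g$, with eigenvalues $\zeta_i$. For $i\ne j$, we have
\[ \bar Q(z_i+z_j)=(\zeta_j-\zeta_i)\,(A\wedge B)(z_i,z_j). \]
The moduli of the eigenvalues are at least $e^{-Cn}$, and their consecutive ratios are at least $e^c$. So $|\zeta_i-\zeta_j|\ge e^{-Cn}$, and the spectral projectors $\prod_{j\ne i}(g-\zeta_j)/(\zeta_i-\zeta_j)$ have norm at most $e^{Cn}$. Since $A\wedge B$ has norm $1$, one of the numbers $|(A\wedge B)(z_i,z_j)|$ is at least $e^{-Cn}$. Therefore $\|\bar Q\|\ge e^{-Cn}$.
\end{proof}

\subsection{Pairs of words}

Fix an integer $M\geq2$ such that $L=\log M$ satisfies $7C_1\log2\le\delta L/8$. For large $n$, put
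\[ k_0=\lceil(\chi_1+2\eps)n/L\rceil,\qquad k_1=\lceil C_1n/L\rceil+1 . \]
Given $\alpha$, the \emph{class} of a word $w$ of length $n$ consists of its last letter and of the integer $\lfloor\log m_\alpha[w]\rfloor$. By (G2), there are $O(n)$ classes. A \emph{$k$-pair} is a pair of words of the same class such that
\[ M^{-k-1}\le|Z(w)-Z(w')|<M^{-k}. \]
For each $k$, choose a maximal family of disjoint $k$-pairs, measurably in $\alpha$. From now on, only the pairs of this family are called $k$-pairs. Let $P_k$ be the probability that $W_n$ belongs to a $k$-pair.

\begin{lem}\label{pairs}
For large $n$, we have $\sum_{k_0\le k<k_1}P_k\ge\delta n/(24L)$.
\end{lem}

\begin{proof}
Let $\cD_k$ be the cube containing $Z(W_n)$ in the standard grid of side $M^{-k}$. By \eqref{affine}, each coordinate of $Z(W_n)$ is within $Ce^{-\tau_n}$ of $Y$. Given $\lfloor M^{k_0}Y\rfloor$ and $\lfloor\tau_n\rfloor$, there are thus at most $C(1+e^{k_0L-\tau_n})^6$ possible values of $\cD_{k_0}$. The variable $\lfloor\tau_n\rfloor$ takes $O(n)$ values. Using Proposition \ref{formula}, (I1) and the ergodic theorem, we get
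\[
H(\cD_{k_0}\mid\alpha)\le pk_0L+6\,\E(k_0L-\tau_n)_++o(n)\le(\eta+14\eps)n+o(n).
\]
On the other hand, $H(W_n\mid\alpha)=nh$. By Lemma \ref{sep}, the word $W_n$ is determined by $\alpha$, its class and $\cD_{k_1}$. Since $14\eps=\delta/4$, it follows that for large $n$
\begin{equation}\label{defect}
\sum_{k_0\le k<k_1}H(\cD_{k+1}\mid\cD_k,\text{class},\alpha)\ge\delta n/2 .
\end{equation}
Consider the words of a given class whose image by $Z$ lies in a given cube of side $M^{-k}$, and which belong to no $k$-pair. By maximality, their images are at mutual distances less than $M^{-k-1}$. So they meet at most $2^6$ cubes of the next grid. The other words meet at most $M^6$ such cubes. Conditioning on whether $W_n$ is paired, we see that the $k$th term of \eqref{defect} is at most $7\log2+6LP_k$. There are at most $C_1n/L+2$ terms, and the lemma follows from the choice of $L$.
\end{proof}

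\subsection{Proof of Proposition \ref{main}}

We will choose, in this order, a length $\lambda$ and integers $q$ and $j$, and then let $n$ tend to infinity. The constants $C$, $c$, $c_1$ and $L_1$ below depend on none of these four parameters. Sums over $k$ run over $k_0\le k<k_1$.

\medskip\noindent\emph{Extending the pairs.}
Let $\{w,w'\}$ be a $k$-pair with last letter $a$, and let $\Delta=\pi_w-\pi_{w'}$. We have $|\Delta|\ge M^{-k-1}$ at one of the six points. By Lemmas \ref{sep} and \ref{shape}, there is a word $\bar v$ following $a$, of fixed length $q_0$, such that $|\Delta|\ge M^{-k-1}/2$ on $\xi(K_{\bar v})$. Choose one such $\bar v$ for each pair.

Let $q\ge q_0$ and $N=n+q$. An \emph{extended $k$-pair} is a pair $\{wv,w'v\}$, where $v$ has length $q$ and begins with $\bar v$. For given $\alpha$ and $k$, the extended pairs are disjoint. By (G1) and (G2), we have $m_\alpha[wv]\asymp m_\alpha[w'v]$, and $\bar v$ follows $w$ or $w'$ with conditional probability at least $c$. So Lemma \ref{pairs} gives a constant $c_1>0$ such that
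\begin{equation}\label{many}
\sum_k\Prob(W_N\text{ belongs to an extended $k$-pair})\ge c_1n .
\end{equation}

Let $\nu$ and $\nu'$ be the conditional laws of $Y$ given the two words of an extended pair. They are nearly translates of each other. Indeed, let $D$ be the value of $\Delta$ at some point of $\xi(K_v)$. Then
\[ M^{-k-1}/2\le|D|\le CM^{-k},\qquad |\Delta-D|\le C\theta^qM^{-k}\ \text{ on }\xi(K_v). \]
The measures $\nu$ and $\nu'$ are the images of $m_{\alpha wv}$ and $m_{\alpha w'v}$ by $\pi_w\circ\rho(\gamma_v)\circ X$ and $\pi_{w'}\circ\rho(\gamma_v)\circ X$. By (G3), these two laws on futures differ by at most $C\theta^q$ in total variation. Moreover, translating $G_r$ by $z$ changes it by at most $|z|/r$ in $L^1$. Hence
\begin{equation}\label{translate}
\|\nu'*G_r-(\nu*G_r)(\cdot+D)\|_1\le C\theta^q\qquad\text{for all }r\ge M^{-k}.
\end{equation}
Fix $L_1\ge0$ such that we always have $|D|\le\kappa'e^{L_1}M^{-k}$, with $\kappa'$ as in Lemma \ref{detect}.

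\medskip\noindent\emph{Discarding the smooth scales.}
Let $\lambda\ge L$. Say that $k$ is \emph{smooth} for $(\alpha,W_N)$ if the conditional law $\nu$ of $Y$ satisfies $e'_\nu>1-\kappa$ on the interval $[kL-L_1-2\lambda,\,kL-L_1]$. By \eqref{affine}, $e_\nu(t)=e_{\alpha_N}(t-\tau_N)$.

Assume that $n$ is large and that $\tau_N\le(\chi_1+\eps)n$; this event has probability tending to $1$. For each smooth $k$, the interval of length $L$ starting at $kL-L_1-2\lambda-\tau_N$ is contained in $\mathcal S_\lambda(\alpha_N)\cap[0,2C_1n]$. These intervals have disjoint interiors, and $\alpha_N$ has the law of $\alpha$. By Lemma \ref{rough}, we can therefore fix $\lambda$, independently of $q$, such that the expected number of smooth $k$ is at most $c_1n/2$ for large $n$.

Call an extended $k$-pair \emph{useful} if $k$ fails to be smooth for at least one of its two words. By \eqref{many},
\begin{equation}\label{useful}
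\sum_k\Prob(W_N\text{ belongs to a useful $k$-pair})\ge c_1n/2 .
\end{equation}

\medskip\noindent\emph{The gain of information.}
Consider a useful pair, ordered so that $k$ is not smooth for the word giving $\nu$. Lemma \ref{detect} applies at some scale $r$ between $e^{L_1}M^{-k}$ and $e^{L_1+2\lambda}M^{-k}$. It gives
\[ \|(\nu*G_r)(\cdot+D)-\nu*G_r\|_1\ge2c_2,\qquad\text{where }c_2=\kappa'e^{-L-L_1-2\lambda}/8 . \]
If $q$ is large, \eqref{translate} then gives $\|\nu*G_r-\nu'*G_r\|_1\ge c_2$. Convolution contracts $L^1$, so the same inequality holds at the finer scale $r=M^{-k}$. At the coarser scale $r=M^{j-k}$, however, \eqref{translate} gives
\[ \|\nu*G_r-\nu'*G_r\|_1\le C(\theta^q+M^{-j}). \]
By (I4), we can fix $q$ and $j$ so large that, conditionally on $\alpha$ and on $W_N$ belonging to a given useful $k$-pair,
\[ I(W_N;Y_{kL})-I(W_N;Y_{(k-j)L})\ge c_3, \]
where $c_3>0$ does not depend on $n$, $k$, $\alpha$ or the pair.

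Now partition the words of length $N$ into useful $k$-pairs and singletons, and condition on the element of this partition containing $W_N$. By (I3),
\[ \Phi_N(kL)-\Phi_N((k-j)L)\ge c_3\,\Prob(W_N\text{ belongs to a useful $k$-pair}). \]
We sum over $k$. The intervals $[(k-j)L,kL)$ overlap at most $j$ times, so \eqref{useful} yields
\[ j\big(\Phi_N(\infty)-\Phi_N((k_0-j)L)\big)\ge c_1c_3n/2 \]
for all large $n$. This contradicts Lemma \ref{little}. We have proved Proposition \ref{main}, and hence Theorem C.\qed

\section{Dimension of the limit set}

\subsection{Anosov representations}\label{anosov}

We prove Theorem B. The map $w\mapsto\gamma_w$ has fibres of bounded cardinality. Indeed, if $\gamma_w=\gamma_{w'}$ and the last letters agree, then $K_w=K_{w'}$. So one word is a prefix of the other, and the difference of their lengths is bounded by (C2). Moreover, every element of $\Gamma$ is at bounded distance from a geodesic ray issued from the identity, hence from some $\gamma_w$. Thus $s=s(\rho)$ is also the critical exponent of $\sum_w\varphi^s(\rho(\gamma_w))$. In other words, the potential
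\[ -s\tau\quad(\text{if }s\le1),\qquad -\tau-(s-1)\tau'\quad(\text{if }s\ge1) \]
has pressure zero. From now on, $m$ is its equilibrium state, so that
\begin{equation}\label{gibbs}
m[w]\asymp\varphi^s(\rho(\gamma_w)).
\end{equation}
Its entropy is $s\chi_1$ in the first case and $\chi_1+(s-1)\chi_2$ in the second one. By Theorem C, $\mu$ is exact dimensional of dimension $s$. Since its support is $\Lambda$, every non-empty open subset of $\Lambda$ has Hausdorff dimension at least $s$.

For the upper bound, let $r>0$ be small. If $s\ge1$, stop each sequence at the first word $w$ with $(\sigma_3/\sigma_1)(\rho(\gamma_w))\le r$. By Lemma \ref{shape}, $\xi(K_w)$ is covered by $Cr^{-1}(\sigma_2/\sigma_1)(\rho(\gamma_w))$ balls of radius $r$, and this number is $\asymp r^{-s}m[w]$. If $s\le1$, stop when $\sigma_2/\sigma_1\le r$ instead. Then $\xi(K_w)$ has diameter at most $Cr$, and $r^{-s}m[w]\asymp1$. In both cases, $\Lambda$ is covered by $Cr^{-s}$ balls of radius $r$. Its upper box dimension is therefore at most $s$. The same covering inside each cylinder gives
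\begin{equation}\label{upper}
\cH^s|_\Lambda\le C\mu .
\end{equation}

It remains to identify $\mu$. For $\gamma\in\Gamma$ and $x\in\partial\Gamma$, let $f_1,f_2,f_3$ be the factors by which $\rho(\gamma)$ acts on the successive quotients of the flag $(\xi(x),\xi^*(x))$. A \emph{Patterson--Sullivan measure associated to $\varphi^s$} is the image by $\xi$ of a probability measure $\mu_0$ on $\partial\Gamma$ such that
\[ \mu_0(\gamma O)=\int_O(f_2/f_1)^{\min(s,1)}(f_3/f_1)^{\max(s-1,0)}\,d\mu_0 \]
for all $\gamma$ and all Borel sets $O$. Such a measure exists \cite{Sam}, and it has full support by minimality. If $w$ ends with $a$, then $f_i\asymp\sigma_i(\rho(\gamma_w))$ on $K'_a$. Hence $\mu_0(K_w)\asymp m[w]$ by \eqref{gibbs}. In particular, $\mu_0$ has no atoms and gives no mass to the boundaries of the $K_w$. It follows that $\xi_*\mu_0\asymp\mu$. Theorem B is proved.\qed

\subsection{Hyperbolic actions}

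We prove Theorem A. After scaling its matrices to have determinant $1$, a hyperbolic action is Anosov \cite{Bar10}. Its limit set is $\Lambda(\rho)$, which is not a line when $f$ is not projective \cite[Corollary 4.15 and Lemma 4.16]{Bar01}. Scaling does not affect ratios of singular values, so we keep the matrices of the introduction. We identify $\partial\Gamma$ with $d_\infty$, so that $\xi$ is the restriction of $f$.

For periodic $\omega$, the line $E_2(\omega)$ is the middle eigendirection of an element of $\rho(\Gamma)$. This is the common fixed point. By density, $E_2$ is constantly equal to this point. Hence $\sigma_2(g_n)\asymp1$, and $\sigma_1(g_n),\sigma_3(g_n)$ are comparable to the singular values of the induced map on $\R^3/E_2$, which is the linear part. The singular values of $\rho_1(\gamma)$ are $\asymp e^{u(\gamma)\pm\ell(\gamma)/2}$. Therefore
\[ \varphi^s(\rho(\gamma))\asymp e^{-u(\gamma)-(s-\frac12)\ell(\gamma)}\qquad(s\ge1), \]
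first for the elements $\gamma_w$, and then for all elements.

We have $P(0)=1$. Grouping $\gamma$ with $\gamma^{-1}$ shows that $P(u)\ge1$, and the inequality $|u(\gamma)|\le\|u\|\ell(\gamma)$ shows that $P(u)\le1+\|u\|<\frac32$. It follows that $s(\rho)=\frac12+P(u)$, and Theorem B gives the first assertions.

The exponent $P(u)$ is the pressure, for the geodesic flow of the surface, of a closed $1$-form representing $-u$ \cite{PPS}. This form has zero mean for the Liouville measure. If $P(u)=1$, the Liouville measure is thus an equilibrium state both for this form and for the zero potential. The two potentials are then cohomologous. So $u$ vanishes on every closed geodesic, that is, $u=0$.

Finally, assume that $u=0$. If $w$ ends with $a$, then $\rho_0(\gamma_w)$ expands the vectors representing $K'_a$ by a factor $\asymp e^{\ell(\gamma_w)/2}$. Hence the arc $K_w$ has length $\asymp e^{-\ell(\gamma_w)}\asymp m[w]$. So $\mu$ is comparable to the image by $f$ of the length measure on $d_\infty$, and the last assertion follows from Theorem C.\qed

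\section{The critical Hausdorff measure}

We keep the measure $m$ of section \ref{anosov}.

\begin{lem}\label{bounded}
If $s=s(\rho)>1$ and $\cH^s(\Lambda)>0$, then $\nu_\beta(O)\le C|O|$ for every past $\beta$ and every open interval $O$.
\end{lem}

\begin{proof}
The set where $\mu$ has infinite upper $s$-density is $\cH^s$-null \cite[Theorem 6.9]{Mat}. By \eqref{upper}, there is then a Borel set $\Lambda_0$ with $\mu(\Lambda_0)>0$, such that $\mu(\Lambda_0\cap B)\le Cr^s$ for every ball $B$ of radius $r$. By martingale convergence and ergodicity, we can choose $\omega$ with dense forward orbit such that $m([W_n]\setminus X^{-1}\Lambda_0)=o(m[W_n])$.

Consider the futures following $\alpha$ which begin with $W_n$, and whose shift by $T^n$ has its value of $Y$ in $O$. Their measure is $\asymp m[W_n]\nu_{\alpha_n}(O)$. By \eqref{affine} and Lemma \ref{shape}, their image by $X$ is covered by $C(1+e^{-\tau_n}|O|/r)$ balls of radius $r=e^{-\tau'_n}$. Since $m[W_n]\asymp e^{-\tau_n}r^{s-1}$, we obtain
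\[ \nu_{\alpha_n}(O)\le C\big(|O|+e^{\tau_n-\tau'_n}\big)+o(1)=C|O|+o(1). \]
Along a subsequence, $\alpha_n$ tends to $\beta$. By (G3), $\nu_{\alpha_n}$ then tends weakly to $\nu_\beta$, up to reflection. The lemma follows.
\end{proof}

\begin{prop}\label{vanish}
Every closed oriented surface group has hyperbolic actions with $u=0$ such that $\dim_H\Lambda(\rho)=\frac32$ and $\cH^{3/2}(\Lambda(\rho))=0$.
\end{prop}

\begin{proof}
Cut the surface along a separating simple closed geodesic $\gamma_0$, so that $\Gamma$ is the amalgam of two free groups $\Gamma_1$ and $\Gamma_2$ over $\langle\gamma_0\rangle$. Choose the metric with $\gamma_0$ very short. A test function equal to $1$ on the convex core shows that the bottom of the spectrum of $\mathbf H^2/\Gamma_1$ is less than $\frac14$. By \cite{Sul}, the limit set $\Lambda_1\subset\partial\Gamma$ of $\Gamma_1$ has dimension $\delta_1>\frac12$.

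The cocycles on $\Gamma_2$ form a space of dimension at least $4$, so some non-zero one vanishes on $\gamma_0$. Extend it by zero on $\Gamma_1$, and use it as the translation part $c$. It is not a coboundary, because $\rho_0(\gamma_0)$ has no non-zero fixed vector. Thus $\Lambda(\rho)$ is not a line, and it has dimension $\frac32$. On the other hand, $\xi(\Lambda_1)\subset d_\infty$.

Choose $\omega$ whose forward endpoint lies in $\Lambda_1$ and is not an endpoint of any arc $K_w$. By quasi-convexity, the elements $\gamma_{W_n}$ stay at bounded distance from $\Gamma_1$. Along a subsequence, they lie in one coset $\Gamma_1\gamma_*$, the word $W_n$ ends with one letter $a$, and $\alpha_n$ converges to a past $\beta$. Then $\Lambda_2=\gamma_*^{-1}\Lambda_1$ meets the interior of $K'_a$. It also contains the backward endpoint of $\beta$, which is the limit of $\gamma_{W_n}^{-1}$. So $\xi(\Lambda_2)$ lies in a line through $V(\beta)$, and $\pi_\beta$ takes a single value $z$ on $\xi(\Lambda_2\cap K'_a)$.

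Let $\frac12<\delta_2<\delta_1$ and let $r$ be small. Stop the sequences following $a$ at the first word $w$ such that $K_w$ has length at most $r^2$. The set $\Lambda_2\cap K'_a$ has dimension $\delta_1$, so it meets at least $r^{-2\delta_2}$ of these arcs. For each of them, $m_\beta[w]\asymp r^2$ and $(\sigma_2/\sigma_1)(\rho(\gamma_w))\asymp r$. By Lemma \ref{shape},
\[ \nu_\beta\big((z-Cr,z+Cr)\big)\ge c\,r^{2-2\delta_2}. \]
This is not $O(r)$, so $\cH^{3/2}(\Lambda(\rho))=0$ by Lemma \ref{bounded}.
\end{proof}

\section{Conclusion}

The dimension of the limit set is now known for every Anosov action on the projective plane. Some finer questions are left unanswered here.

\medskip\noindent\textbf{Question 1}\quad Is $\cH^s(\Lambda(\rho))$ positive for some hyperbolic action without invariant line? The examples of Proposition \ref{vanish} come from a large subgroup preserving a line. Is this the only obstruction?

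\medskip\noindent\textbf{Question 2}\quad Our proof uses (G3) in an essential way. Which ergodic measures, other than Gibbs measures, satisfy the formula of Theorem C?

\medskip\noindent\textbf{Question 3}\quad Can the pairing argument be applied to the conditional measures on the fibres of $\pi_\alpha$? This would give access to the dimension of Gibbs measures on the flag variety.

\begin{thebibliography}{99}\small

\bibitem{BHR} B. B\'ar\'any, M. Hochman, A. Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures}, Invent. Math. 216 (2019).

\bibitem{Bar01} T. Barbot, \emph{Flag structures on Seifert manifolds}, Geom. Topol. 5 (2001) 227--266.

\bibitem{Bar10} T. Barbot, \emph{Three-dimensional Anosov flag manifolds}, Geom. Topol. 14 (2010).

\bibitem{BPS} J. Bochi, R. Potrie, A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

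\bibitem{Bow75} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470 (1975).

\bibitem{Bow79} R. Bowen, \emph{Hausdorff dimension of quasi-circles}, Publ. Math. IH\'ES 50 (1979).

\bibitem{BS} R. Bowen, C. Series, \emph{Markov maps associated with Fuchsian groups}, Publ. Math. IH\'ES 50 (1979).

\bibitem{CT} R. Canary, K. Tsouvalas, \emph{Topological restrictions on Anosov representations}, J. Topol. 13 (2020).

\bibitem{CoT} T. Cover, J. Thomas, \emph{Elements of information theory}, second edition, Wiley (2006).

\bibitem{FH} D.-J. Feng, H. Hu, \emph{Dimension theory of iterated function systems}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{Hoc} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

\bibitem{JLPX} Y. Jiao, J. Li, W. Pan, D. Xu, \emph{On the dimension of limit sets on $\mathbb P(\mathbb R^3)$ via stationary measures: variational principles and applications}, arXiv:2311.10262.

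\bibitem{KK} S. Kittle, C. Kogler, \emph{Dimension of contracting on average self-similar measures}, preprint (2025).

\bibitem{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms II}, Ann. of Math. 122 (1985).

\bibitem{LPX} J. Li, W. Pan, D. Xu, \emph{On the dimension of limit sets on $\mathbb P(\mathbb R^3)$ via stationary measures: the theory and applications}, arXiv:2311.10265.

\bibitem{LPZ} J. Li, W. Pan, Z. Zhang, \emph{Dimension of affine iterated function systems on $\mathbb R^d$}, arXiv:2610.15485.

\bibitem{Liu} P. Liu, \emph{Hausdorff dimension of graphs of Weierstrass-type functions}, arXiv:2612.15169.

\bibitem{Mak} P. Maker, \emph{The ergodic theorem for a sequence of functions}, Duke Math. J. 6 (1940).

\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press (1995).

\bibitem{PPS} F. Paulin, M. Pollicott, B. Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque 373 (2015).

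\bibitem{PSW} M. B. Pozzetti, A. Sambarino, A. Wienhard, \emph{Anosov representations with Lipschitz limit set}, Geom. Topol. 27 (2023).

\bibitem{RS} H. Ren, W. Shen, \emph{A dichotomy for the Weierstrass-type functions}, Invent. Math. 226 (2021).

\bibitem{Sam} A. Sambarino, \emph{A report on an ergodic dichotomy}, Ergodic Theory Dynam. Systems 44 (2024).

\bibitem{Ser} C. Series, \emph{Symbolic dynamics for geodesic flows}, Acta Math. 146 (1981).

\bibitem{Sul} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).

\bibitem{Var} P. Varj\'u, \emph{Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. 32 (2019).

\bibitem{Yao} Z. Yao, \emph{Hausdorff dimension of Anosov subgroups' limit sets with special self-affine complexity}, arXiv:2604.18365.

\bibitem{You} L.-S. Young, \emph{Dimension, entropy and Lyapunov exponents}, Ergodic Theory Dynam. Systems 2 (1982).

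\end{thebibliography}

\end{document}
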